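\documentclass[oneside,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Def}{\medskip\noindent{\bf Definition}: }
\newcommand{\bbp}{\mathbb{P}}
\newcommand{\bbh}{\mathbb{H}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\rH}{\widetilde{H}}
\newcommand{\sm}{\setminus}
\newcommand{\clc}{\mathrm{clc}}
\DeclareMathOperator{\Core}{Core}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

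\begin{document}

\title[Separating spheres and splittings]{Separating spheres and splittings of hyperbolic and relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend to higher dimensions Bowditch's theorem relating local cut points in the boundary of a hyperbolic group to splittings over $2$-ended subgroups. Let $G$ be a hyperbolic group whose boundary is locally simply connected and is neither a circle nor a $2$-sphere. We show that $G$ splits over a virtual surface group if and only if some arc locally separates $\partial G$. In that case the topology of $\partial G$ determines a canonical splitting of $G$ over such subgroups.

For every $n\geq 2$ we show that a relatively hyperbolic group splits if its Bowditch boundary is suitably acyclic below dimension $n$, is separated by an $(n-1)$-sphere, and is not a homology $n$-sphere. The separating sets may be wildly embedded, and may have only two complementary components.
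\end{abstract}


\maketitle

\section{Introduction}

The Gromov boundary $\partial G$ of a hyperbolic group, and more generally the Bowditch boundary $\partial(G,\bbp)$ of a relatively hyperbolic group \cite{Bow12}, is a compact metrizable space whose topology reflects the ways in which $G$ splits. Two instances of this principle are classical. By Stallings' theorem, $\partial G$ is disconnected exactly when $G$ splits over a finite subgroup. When $\partial G$ is connected it is also locally connected \cite{BM91,Swa96}, and Bowditch \cite{Bow98} proved that, unless it is a circle, it has a local cut point exactly when $G$ splits over a $2$-ended subgroup. Haulmark \cite{Hau19} carried the study of local cut points over to relatively hyperbolic groups, and Haulmark and Hruska \cite{HH23} recovered the JSJ decomposition from the Bowditch boundary. Results of this kind underlie the classification of $1$-dimensional boundaries \cite{KK00,Hau19}.

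Finite groups and $2$-ended groups have boundaries $S^{-1}$ and $S^0$, so the next case is that of surface groups and circles. Here much less is known. Delzant and Papasoglu \cite{DP10} showed that the most naive extension of Bowditch's theorem fails: there are hyperbolic groups which do not split, but whose boundaries have large dimension and are separated by Cantor sets. The closest positive result is due to Margolis \cite{Mar18}, and is a partial extension of Papasoglu's theorem on separating lines \cite{Pap05}. It says that a group of type $FP_{n+1}$ splits if a coarse Poincar\'e duality space of dimension $n$ separates it into at least \emph{three} essential components. With two components the separating set may cross its translates, and in that case Margolis obtains only a codimension one subgroup. Beeker and Lazarovich \cite{BL18} use crossing surface subgroups to recognize when $\partial G$ is a $2$-sphere. Haulmark and Manning \cite{HM26} build cube complexes and trees from cut sets in the boundary, assuming that the translates of these sets form a null family and, for trees, that they do not cross.

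Our first theorem is the analogue of Bowditch's theorem one dimension higher. It makes no assumption on the number of complementary components, on crossings, or on the way the separating set is embedded.

\begin{theorem}[Surface Splitting Theorem]
\label{thm:surface}
Let $G$ be a non-elementary hyperbolic group. Assume that $\partial G$ is locally simply connected and is not homeomorphic to $S^1$ or $S^2$. Then the following are equivalent:
\begin{enumerate}
\item some arc locally separates $\partial G$;
\item some simple closed curve separates $\partial G$;
\item $G$ has a codimension one subgroup which is a virtual surface group;
\item $G$ splits over a virtual surface group;
\item $G$ splits over a quasiconvex virtual surface group.
\end{enumerate}
\end{theorem}

A closed set $E$ \emph{locally separates} a space if $U\sm E$ is disconnected for some connected open set $U$. A \emph{virtual surface group} contains the fundamental group of a closed aspherical surface with finite index. Local simple connectedness is understood to include local path connectedness; Barrett \cite{Bar20} has shown that for one-ended $G$ it holds if and only if the complement of each point of $\partial G$ is simply connected. We use only its consequence for mod $2$ cohomology.

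The theorem shows that, among these groups, splitting over a virtual surface group depends only on the homeomorphism type of the boundary. In particular it is a quasi-isometry invariant. The implication from (3) to (5) is a counterpart for surface groups of the Algebraic Torus Theorem \cite{DS00}. The $2$-sphere must be excluded because of non-Haken hyperbolic $3$-manifolds. (That case is the subject of Cannon's conjecture, a proof of which was recently announced \cite{OAI26}; we do not use it.) Some connectivity hypothesis is also needed. One can thread an arc through a separating Cantor set in the Menger curve, while random groups have Menger curve boundary and do not split \cite{DGP11}.

As in Bowditch's work, the splitting can be chosen canonically.

\begin{theorem}[Decomposition Theorem]
\label{thm:decomposition}
Let $G$ satisfy the hypotheses and the equivalent conditions of Theorem \ref{thm:surface}. Then there is a simplicial tree $T$ on which the full homeomorphism group of $\partial G$ acts, with the following properties.
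\begin{enumerate}
\item The quotient $T/G$ is finite. The edge stabilizers in $G$ are quasiconvex virtual surface groups, and $G$ splits over each of them.
\item Every simple closed curve which separates $\partial G$ lies in the limit set of a quasiconvex subgroup which has planar boundary and fixes a vertex of $T$.
\end{enumerate}
\end{theorem}

The method works in every dimension, and for relatively hyperbolic groups.

\begin{theorem}[Splitting Theorem]
\label{thm:splitting}
Let $n\geq 2$, and let $(G,\bbp)$ be a relatively hyperbolic group whose boundary $M=\partial(G,\bbp)$ is $n$-admissible. Assume one of the following:
\begin{enumerate}
\item[(a)] an embedded $(n-1)$-sphere separates $M$;
\item[(b)] $\bbp$ is empty and an embedded $(n-1)$-cell locally separates $M$.
\end{enumerate}
Then either $M$ is a mod $2$ homology $n$-sphere, or $G$ splits over a subgroup of a relatively quasiconvex subgroup whose limit set has mod $2$ cohomological dimension $n-1$.
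\end{theorem}

A finite-dimensional compact metric space $M$ with more than one point is \emph{$n$-admissible} if it is cohomologically locally connected through degree $n-1$, and
\[
\rH^i(M)=0=\rH^i\bigl(M\sm\{x\}\bigr)\qquad\text{for all $x\in M$ and $i\leq n-1$.}
\]
Here and below, cohomology is \v{C}ech cohomology with mod $2$ coefficients. For $n=1$ this says that $M$ is a Peano continuum without cut points, which is the setting of \cite{Bow98} and the case to which \cite{Hau19} reduces. A \emph{mod $2$ homology $n$-sphere} is a compact homology $n$-manifold over $\mathbb{Z}/2$ with the cohomology of $S^n$. For hyperbolic groups the hypotheses simplify.

\begin{corollary}
\label{cor:hyperbolic}
Let $n\geq 2$, and let $G$ be a hyperbolic group whose boundary is locally $(n-1)$-connected and is locally separated by an $(n-1)$-cell. Then $G$ splits, or $\partial G$ is a mod $2$ homology sphere of dimension at most $n$.
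\end{corollary}

For $n\geq 3$ we do not determine the isomorphism type of the edge group, and in Theorem \ref{thm:splitting} we do not claim that the splitting is relative to $\bbp$.

\subsection{Method of proof}

It helps to think of three copies of a compact hyperbolic $3$-manifold glued along their totally geodesic boundary. The limit set of each piece is a Sierpinski carpet. Every circle in such a carpet separates the boundary, but only the peripheral circles give canonical splittings. Starting from an arbitrary separating circle, we must first find the carpet and then find its peripheral circles.

Separation by an $(n-1)$-sphere produces a class $\alpha\in H^n(M)$ through the Mayer--Vietoris sequence. We study the \emph{core} of $\alpha$, the set of points near which $\alpha$ can be supported. In the example this is the carpet. Cores take the place of Bowditch's necklaces, and they are a boundary version of Kleiner's mobility sets, which are described and used in \cite{Mar18}. Local connectedness implies that the cores form a null family, so no geometric control on the sphere is needed.

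The main step, carried out in Section \ref{sec:cores}, is to show that along the core of $\alpha$ the dualizing complex of $M$ has that of an $n$-manifold as a direct summand. If the core is all of $M$, then $M$ is a homology manifold; this is in the spirit of theorems of Farrell \cite{Far75} and Bestvina \cite{Bes96}. Otherwise the summand yields linking numbers, which divide the complement of the core into \emph{domains} as though the core were embedded in $S^n$. The key fact (Proposition \ref{prop:noncrossing}) is that the core of any other class meets at most one domain. This replaces the hypothesis of three complementary components. In Sections \ref{sec:walls} and \ref{sec:splitting} we turn it into an action on a tree.

When $n=2$, linking numbers are strong enough to imitate plane topology. In Section \ref{sec:circles} we show that every nontrivial component of a core is planar and that its domains are bounded by circles. These circles give the tree of Theorem \ref{thm:decomposition}, and Section \ref{sec:surface} completes the proofs.

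Local connectedness is used in an essential way, and we leave the following open.

\begin{problem}
Does Theorem \ref{thm:surface} hold if $G$ is only assumed to be one-ended and simply connected at infinity?
\end{problem}

\section{Preliminaries}
\label{sec:prelim}

Throughout, $k=\mathbb{Z}/2$. We write $H^*$ and $H^*_c$ for sheaf cohomology and its compactly supported version, with coefficients in $k$ unless indicated, and $V^*$ for the dual of a vector space $V$. A closed set \emph{separates} a space if its complement is disconnected. We often use the fact that if a nowhere dense closed set contains a separating set, then it separates. A family of subsets of a metric space is \emph{null} if, for each $\epsilon>0$, only finitely many members have diameter greater than $\epsilon$.

\subsection{Boundaries and limit sets}

Let $(G,\bbp)$ be a non-elementary relatively hyperbolic group, and fix a metric on $M=\partial(G,\bbp)$. Hyperbolic groups are the case $\bbp=\emptyset$. The action of $G$ on $M$ is a minimal convergence action, and every point of $M$ is conical or bounded parabolic \cite{Bow12}. Recall that $x$ is \emph{conical} if there are $g_i\in G$ and points $a\neq b$ such that $g_ix\to a$ and $g_i\to b$ locally uniformly on $M\sm\{x\}$. We need two results of Tukia \cite{Tuk94,Tuk98}.
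\begin{enumerate}
\item[(B1)] Given two disjoint nonempty open sets, some loxodromic element has its attracting point in the first and its repelling point in the second.
\item[(B2)] The action on pairs of distinct points is cocompact. Thus there is $\epsilon_0>0$ such that every set with at least two points has a translate of diameter greater than $\epsilon_0$.
\end{enumerate}

The following is proved in \cite[Section 4]{HM26}, where a version of it is also credited to Ha\"{\i}ssinsky, Paoluzzi and Walsh.

\begin{proposition}
\label{prop:null-qc}
Let $F\subset M$ be a closed set with at least two points and no isolated parabolic point. If the translates of $F$ form a null family, then $\Stab_G(F)$ is relatively quasiconvex with limit set $F$.
\end{proposition}

A quasiconvex subgroup of a hyperbolic group is hyperbolic, and its boundary is homeomorphic to its limit set. We collect what we need about such boundaries.

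\begin{theorem}
\label{thm:known}
Let $H$ be an infinite hyperbolic group.
\begin{enumerate}
\item The boundary $\partial H$ is finite-dimensional, and $H^q(H;kH)\cong\rH^{q-1}(\partial H)$ equivariantly \cite{BM91}.
\item The mod $2$ cohomological dimension of $\partial H$ is the largest $m$ such that $H^m(\partial H)\neq 0$ \cite{BM91,Dra06}.
\item The components of $\partial H$ with more than one point form a null family, and each is a Peano continuum without cut points \cite{Dun85,BM91,Bow98,Swa96}.
\item If $\partial H$ is a circle, then $H$ is a virtual surface group \cite{Tuk88,Gab92,CJ94}.
\end{enumerate}
\end{theorem}

The components in (3) are the limit sets of the one-ended vertex stabilizers in a Dunwoody decomposition of $H$. In a Peano continuum without cut points, any two points lie on a simple closed curve \cite{Why42}.

\subsection{Splittings}

A group $G$ \emph{splits over} $C$ if $G=A*_CB$ with $A\neq C\neq B$, or $G=A*_C$. If $G$ acts on a tree without inversions and an edge $e$ lies on the axis of a hyperbolic element, then collapsing the other orbits of edges shows that $G$ splits over $\Stab_G(e)$. A finitely generated group with no hyperbolic element fixes a vertex \cite{Ser80}. A subgroup of a finitely generated group has \emph{codimension one} if its Schreier graph has more than one end. This holds for the edge group of a splitting, and it passes to subgroups of finite index \cite{Sco77}.

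\subsection{Admissible spaces}

Our reference here is \cite[Sections II.16 and II.17]{Bre97}. A locally compact metrizable space $Y$ has $\dim_kY\leq m$ if $H^p_c(U)=0$ for all open $U\subset Y$ and all $p>m$. In that case $H^p_c(Y';\sA)=0$ for all $p>m$, all locally closed $Y'\subset Y$, and all sheaves $\sA$ of $k$-vector spaces. This dimension is at most the covering dimension.

A compact metric space is \emph{cohomologically locally connected through degree $m$}, or $\clc^m$, if every closed neighborhood $N$ of a point contains a closed neighborhood $N'$ of that point such that $\rH^i(N)\to\rH^i(N')$ is zero for $i\leq m$. Locally $m$-connected spaces are $\clc^m$, and $\clc^0$ is the same as locally connected. In a $\clc^m$ space, Wilder's finiteness theorem \cite[II.17.4]{Bre97} says that $H^i(K')\to H^i(K)$ has finite image whenever $K\subset\Int K'$ are compact sets and $i\leq m$.

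\begin{lemma}
\label{lem:finite}
Let $m\geq1$, let $Y$ be a compact $\clc^{m-1}$ space, and let $U,V\subset Y$ be open sets with disjoint closures. Only finitely many classes in $H^m(Y)$ vanish on both $Y\sm U$ and $Y\sm V$.
\end{lemma}

\begin{proof}
The interiors of $P=Y\sm U$ and $Q=Y\sm V$ cover $Y$. Choose closed sets $P'\subset\Int P$ and $Q'\subset \Int Q$ which still cover $Y$. The classes in question form the image of the Mayer--Vietoris map $H^{m-1}(P\cap Q)\to H^m(Y)$. This map factors through the restriction to $H^{m-1}(P'\cap Q')$, which has finite image.
\end{proof}

\begin{lemma}
\label{lem:puncture}
Let $M$ be a compact $\clc^{n-1}$ space with more than one point, and let $x\in M$. The following are equivalent:
\begin{enumerate}
\item $\rH^i(M\sm\{x\})=0$ for $i\leq n-1$;
\item every nonempty compact $K\subset M\sm\{x\}$ lies in a compact $K'\subset M\sm\{x\}$ such that $\rH^i(K')\to\rH^i(K)$ is zero for $i\leq n-1$.
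\end{enumerate}
They hold if $M$ is a Bowditch boundary and $x$ is conical.
\end{lemma}

\begin{proof}
Exhaust $M\sm\{x\}$ by compact sets $K_j\subset\Int K_{j+1}$. For $i\leq n-1$ the bonding maps of the tower $\bigl(\rH^i(K_j)\bigr)_j$ have finite images, so the tower is Mittag-Leffler. By the Milnor sequence its inverse limit is $\rH^i(M\sm\{x\})$. The limit of a Mittag-Leffler tower vanishes exactly when the tower is pro-trivial, which gives the equivalence.

Let $x$ be conical, with $g_j$, $a$ and $b$ as in the definition. Choose closed neighborhoods $N'\subset N$ of $b$, with $a\notin N$, such that $\rH^i(N)\to\rH^i(N')$ is zero for $i\leq n-1$. For large $j$ we have $g_jK\subset N'$ and $g_jx\notin N$, so we may take $K'=g_j^{-1}N$.
\end{proof}

The last argument is the cohomological form of one in \cite{Bar20}. It shows that, for Bowditch boundaries, the condition on $M\sm\{x\}$ in the definition of admissibility need only be checked at parabolic points.

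\begin{lemma}
\label{lem:small}
Let $M$ be a Peano continuum without cut points. For each $\rho>0$ there is $\eta>0$ such that, if $F$ is closed and $\diam F<\eta$, then some component $O$ of $M\sm F$ satisfies $\diam(M\sm O)\leq\rho$.
\end{lemma}

\begin{proof}
For each $x$, the space $M\sm\{x\}$ is connected, locally connected and locally compact. It therefore contains a continuum $K_x$ which contains the complement of the open ball $B(x,\rho/2)$. Let $\eta$ be a Lebesgue number for the cover $\{M\sm K_x\}$. Then $F$ misses some $K_x$, and we let $O$ be the component containing $K_x$.
\end{proof}

\subsection{Duality}
\label{subsec:duality}

Let $M$ be a finite-dimensional Peano continuum, and let $\omega$ be its dualizing complex, an object of the bounded derived category of sheaves of $k$-vector spaces. Verdier duality \cite[Chapter III]{KS90} provides a trace $\tr\colon\bbh^0(M;\omega)\to k$ such that $f\mapsto\tr\circ f_*$ is an isomorphism
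\begin{equation}
\label{eq:verdier}
\Hom(\sA,\omega)\cong\bbh^0(M;\sA)^*
\end{equation}
for every bounded complex $\sA$. In particular $\bbh^{-j}(U;\omega)=H^j_c(U)^*$ for $U$ open, and $\bbh^{-j}_K(M;\omega)=H^j(K)^*$ for $K$ compact. The cohomology sheaf of $\omega$ in degree $-j$ is the local homology sheaf $\sH_j$, whose stalk at $x$ is $\varinjlim_{U\ni x}H^j_c(U)^*$.

For a locally closed set $Y\subset M$ put
\[
h_j(Y)=\bbh^{-j}_c(Y;\omega|_Y).
\]
If $E$ is closed in $Y$, there is a natural long exact sequence
\begin{equation}
\label{eq:les}
\cdots\to h_j(Y\sm E)\to h_j(Y)\to h_j(E)\xrightarrow{\ \partial\ }h_{j-1}(Y\sm E)\to\cdots.
\end{equation}
For an open set $U$ we have $h_j(U)=\varinjlim H^j(K)^*$, the limit being over compact $K\subset U$. Hence $h_j(U)=0$ for $j<0$. Since $M$ is locally connected, $h_0(U)$ is the vector space with basis the components of $U$. The composite of $h_0(U)\to h_0(M)$ with the trace adds the coefficients. We write $[p]$ for the component containing $p$. Informally, $h_j(U)$ is the homology of $U$, and for closed $F$ the group $h_j(F)$ is the homology of the pair $(M,M\sm F)$.

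By \eqref{eq:verdier}, a functional $z\in H^n(M)^*$ is the same thing as a morphism $z\colon k_M[n]\to\omega$. It induces maps
\[
z_*\colon H^p_c(Y)\to h_{n-p}(Y),
\]
which commute with the maps of \eqref{eq:les} and their counterparts in $H^*_c$. For $\gamma\in H^n(M)$ we have $\tr(z_*\gamma)=z(\gamma)$.

\section{Cores of cohomology classes}
\label{sec:cores}

This section is purely topological. Throughout it $M$ is an $n$-admissible space. We allow $n=1$ in Section \ref{subsec:cores}, and assume $n\geq2$ afterwards.

\subsection{Cores}
\label{subsec:cores}
\mbox{}

\Def The \emph{core} of a nonzero class $\alpha\in H^n(M)$ is the set $\Core(\alpha)$ of points $x$ such that $\alpha$ vanishes on every compact subset of $M\sm\{x\}$.

\medskip
Equivalently, $x\in\Core(\alpha)$ if $\alpha$ lies in the image of $H^n_c(U)$ for every open set $U$ containing $x$. The core is the intersection of all compact sets on which $\alpha$ is nonzero, so it is closed. Homeomorphisms of $M$ permute the classes and their cores compatibly.

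\begin{lemma}
\label{lem:null}
For each $\epsilon>0$, only finitely many classes $\alpha$ have a core of diameter greater than $\epsilon$.
\end{lemma}

\begin{proof}
Cover the compact set $\{(x,y)\mid d(x,y)\geq\epsilon\}$ by finitely many products $U\times V$ of open sets with disjoint closures. A class whose core meets $U$ and $V$ vanishes on $M\sm U$ and on $M\sm V$. Now apply Lemma \ref{lem:finite}.
\end{proof}

\begin{lemma}
\label{lem:sheaves}
We have $\sH_j=0$ for $j<n$. Every germ of $\sH_n$ is the germ of some $z\in H^n(M)^*$.
\end{lemma}

\begin{proof}
Let $U\neq M$ be an open neighborhood of $x$. Apply Lemma \ref{lem:puncture} to $K=M\sm U$, and put $V=M\sm K'$. For $j\leq n$, the kernel of $H^j_c(V)\to\rH^j(M)$ is the image of $\rH^{j-1}(K')$. This group maps to zero in $\rH^{j-1}(K)$, so the kernel maps to zero in $H^j_c(U)$.

If $j<n$, then $\rH^j(M)=0$, so $H^j_c(V)\to H^j_c(U)$ is zero. This proves the first claim. If $j=n$, the pullback to $H^n_c(V)$ of any functional on $H^n_c(U)$ kills the kernel of $H^n_c(V)\to H^n(M)$. It is therefore also the pullback of a functional on $H^n(M)$.
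\end{proof}

Write $\sH=\sH_n$. The lemma says that $\sH$ is a quotient of the constant sheaf with stalk $H^n(M)^*$, and that $\sH$ is the highest cohomology sheaf of $\omega$ that can be nonzero. Thus there is a truncation morphism $\omega\to\sH[n]$.

Let $\alpha\neq0$ and $Y=\Core(\alpha)$. If the germ of $z$ at a point $x\in Y$ is zero, then $z$ vanishes on the image of $H^n_c(U)$ for some $U\ni x$, and so $z(\alpha)=0$. Hence evaluation at $\alpha$ descends to a map of sheaves $\sH|_Y\to k_Y$. Composing with the truncation we obtain a morphism
\[
e_\alpha\colon\omega|_Y\to k_Y[n],
\]
which satisfies
\begin{equation}
\label{eq:retract}
e_\alpha\circ z|_Y=z(\alpha)\cdot\mathrm{id}\qquad\text{for all }z\in H^n(M)^*.
\end{equation}
Since some $z$ has $z(\alpha)=1$, the complex $k_Y[n]$ is a retract of $\omega|_Y$.

\begin{proposition}
\label{prop:dichotomy}
Let $\alpha\in H^n(M)$ be nonzero.
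\begin{enumerate}
\item If $\Core(\alpha)=M$, then $M$ is a mod $2$ homology $n$-sphere.
\item If $\Core(\alpha)$ is nowhere dense, then $\dim_k\Core(\alpha)\leq n-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Choose $z$ with $z(\alpha)=1$. By \eqref{eq:retract}, $z\circ e_\alpha$ is a nonzero endomorphism of $\omega$. By \eqref{eq:verdier} we have $\Hom(\omega,\omega)=h_0(M)^*=k$, so this endomorphism is the identity. Thus $\omega\cong k_M[n]$, and $M$ is a homology $n$-manifold. Moreover $H^j(M)^*\cong H^{n-j}(M)$ for all $j$. Since $\rH^i(M)=0$ for $i<n$, the space $M$ has the cohomology of $S^n$.

(2) Let $U\subset M$ be open and $E=U\cap\Core(\alpha)$. Every component of $U$ meets $U\sm E$, so $h_0(U\sm E)\to h_0(U)$ is onto. By \eqref{eq:les}, $h_j(E)=0$ for all $j\leq0$. As $H^p_c(E)$ is a retract of $h_{n-p}(E)$, it vanishes for $p\geq n$.
\end{proof}

A mod $2$ homology $n$-sphere with $n\leq2$ is homeomorphic to $S^n$ \cite[V.16.32]{Bre97}.

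\subsection{Separating sets produce cores}

Let $U\subset M$ be a connected open set, let $E$ be closed in $U$, and let $\phi\colon U\sm E\to k$ be locally constant. Put $P=\phi^{-1}(1)$, so that $H^n_c(P)$ is a direct summand of $H^n_c(U\sm E)$. Define $\delta_\phi$ to be the composite
\[
H^{n-1}_c(E)\to H^n_c(U\sm E)\to H^n_c(P)\to H^n(M)
\]
of the connecting map, the projection, and extension by zero. It depends linearly on $\phi$. We extend $\phi$ to a linear functional on $h_0(U\sm E)$. Since $z_*$ commutes with each of the three maps, we have
\begin{equation}
\label{eq:pairing}
z(\delta_\phi a)=\phi(\partial z_*a)\qquad\text{for all }a\in H^{n-1}_c(E)\text{ and }z\in H^n(M)^*.
\end{equation}

Suppose that $U=M$. Then $\delta_\phi$ is the Mayer--Vietoris map of the closed cover of $M$ by $E\cup\phi^{-1}(0)$ and $E\cup\phi^{-1}(1)$. Its image consists of the classes which vanish on both sets. Each of these sets misses the points of $M\sm E$ at which $\phi$ takes the other value, so the definition of the core gives the following.

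\begin{lemma}
\label{lem:MV}
Let $E\subset M$ be closed and let $\phi\colon M\sm E\to k$ be locally constant. If $\phi$ takes both values on $\Core(\beta)\sm E$, then $\beta$ lies in the image of $\delta_\phi$. \qed
\end{lemma}

The next lemma says that separation by a set of dimension at most $n-1$ is always detected by cohomology.

\begin{lemma}
\label{lem:essential}
Let $U$, $E$ and $\phi$ be as above. If $\dim_kE\leq n-1$ and $\phi$ is not constant, then $\delta_\phi\neq0$. In particular, if a closed set $F$ with $\dim_kF\leq n-1$ separates $M$, then $H^{n-1}(F)\neq0$.
\end{lemma}

\begin{proof}
Consider the spectral sequence $H^p_c(E;\sH_q)\Rightarrow h_{q-p}(E)$. Its nonzero terms have $p\leq n-1$ and $q\geq n$. Hence truncation induces an isomorphism $h_1(E)\cong H^{n-1}_c(E;\sH)$. By Lemma \ref{lem:sheaves}, $\sH$ is a quotient of a direct sum of copies of $k_M$, each mapping in by an element $z\in H^n(M)^*$. The functor $H^{n-1}_c(E;-)$ is right exact, by the dimension bound, and it commutes with direct sums. Therefore $h_1(E)$ is spanned by the elements $z_*a$ with $z\in H^n(M)^*$ and $a\in H^{n-1}_c(E)$.

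Choose $p,q\in U\sm E$ with $\phi(p)\neq\phi(q)$. As $U$ is connected, $[p]+[q]$ lies in the image of $\partial\colon h_1(E)\to h_0(U\sm E)$. Thus $\phi(\partial z_*a)=1$ for some $z$ and $a$, and $\delta_\phi a\neq0$ by \eqref{eq:pairing}.
\end{proof}

\begin{proposition}
\label{prop:produce}
\mbox{}
\begin{enumerate}
\item Let $\Sigma\subset M$ be an $(n-1)$-sphere, and let $[\Sigma]$ generate $H^{n-1}(\Sigma)$. For each non-constant locally constant function $\phi$ on $M\sm\Sigma$, the class $\alpha_\phi=\delta_\phi[\Sigma]$ is nonzero, and its core contains $\Sigma$.
\item If an $(n-1)$-cell locally separates $M$, then some core contains an $(n-1)$-cell.
\end{enumerate}
\end{proposition}

\begin{proof}
By naturality, if $V\subset U$ is open and $a\in H^{n-1}_c(E)$ comes from $H^{n-1}_c(E\cap V)$, then $\delta_\phi a$ comes from $H^n_c(V)$. The mod $2$ orientation class of a connected $(n-1)$-manifold comes from each of its nonempty open subsets. Together with Lemma \ref{lem:essential}, this proves (1).

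For (2), let $\Delta$ be the cell, and let $U$ be a connected open set such that $U\sm\Delta$ carries a non-constant locally constant function $\phi$. Put $E=U\cap\Delta$, and let $E^\circ$ be the part of $E$ in the manifold interior of $\Delta$. Since $E\sm E^\circ$ has dimension at most $n-2$, the map $H^{n-1}_c(E^\circ)\to H^{n-1}_c(E)$ is onto. So $H^{n-1}_c(E)$ is spanned by the orientation classes of the components of $E^\circ$. By Lemma \ref{lem:essential}, $\delta_\phi$ takes one of these to a nonzero class, and the core of that class contains the corresponding component.
\end{proof}

\subsection{Linking numbers and domains}

Fix a nonzero $\alpha\in H^n(M)$ and a closed set $F\subset\Core(\alpha)$ with $F\neq M$. Since $n\geq2$, we have $h_1(M)=H^1(M)^*=0$. Hence $\partial$ maps $h_1(F)$ isomorphically onto the subspace of $h_0(M\sm F)$ spanned by the elements $[p]+[q]$. For $p,q\in M\sm F$ define the \emph{linking class}
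\[
\ell^F_\alpha(p,q)=(e_\alpha)_*\,\partial^{-1}\bigl([p]+[q]\bigr)\in H^{n-1}(F).
\]
It has the following properties.
\begin{enumerate}
\item[(L1)] It depends only on the components of $M\sm F$ containing $p$ and $q$, and $\ell^F_\alpha(p,q)+\ell^F_\alpha(q,r)=\ell^F_\alpha(p,r)$.
\item[(L2)] If $F'\subset F$ is closed, then $\ell^F_\alpha(p,q)$ restricts to $\ell^{F'}_\alpha(p,q)$.
\item[(L3)] The classes $\ell^F_\alpha(p,q)$ span $H^{n-1}(F)$.
\end{enumerate}
The first is clear, and the second is the naturality of \eqref{eq:les}. The third holds because $(e_\alpha)_*\colon h_1(F)\to H^{n-1}(F)$ is onto, by \eqref{eq:retract}.

\Def The \emph{$\alpha$-domains} of $F$ are the equivalence classes in $M\sm F$ for the relation $\ell^F_\alpha(p,q)=0$.

\medskip
Each $\alpha$-domain is a union of components of $M\sm F$. By (L1) we may write $\ell^F_\alpha(D,D')$ for domains $D$ and $D'$, and for fixed $D$ this class determines $D'$. By (L3), if $H^{n-1}(F)\neq0$, then there are at least two $\alpha$-domains, and so $F$ separates $M$.

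\begin{lemma}
\label{lem:formula}
Let $\sigma$ be a linear functional on $H^{n-1}(F)$, fix $q\in M\sm F$, and put $\phi(x)=\sigma\bigl(\ell^F_\alpha(x,q)\bigr)$. Then $\delta_\phi a=\sigma(a)\alpha$ for all $a\in H^{n-1}(F)$.
\end{lemma}

\begin{proof}
We have $\phi(\partial c)=\sigma\bigl((e_\alpha)_*c\bigr)$ whenever $\partial c=[p]+[p']$, and hence for all $c\in h_1(F)$. By \eqref{eq:pairing} and \eqref{eq:retract}, every $z\in H^n(M)^*$ satisfies
\[
z(\delta_\phi a)=\sigma\bigl((e_\alpha)_*z_*a\bigr)=z(\alpha)\,\sigma(a).\qedhere
\]
\end{proof}

\begin{proposition}
\label{prop:noncrossing}
If $\beta\in H^n(M)$ is nonzero and $\beta\neq\alpha$, then $\Core(\beta)$ meets at most one $\alpha$-domain of $F$.
\end{proposition}

\begin{proof}
Suppose that $p,q\in\Core(\beta)\sm F$ and $\ell^F_\alpha(p,q)\neq0$. Choose $\sigma$ with $\sigma\bigl(\ell^F_\alpha(p,q)\bigr)=1$, and define $\phi$ as in Lemma \ref{lem:formula}. Then $\phi(p)\neq\phi(q)$, so $\beta$ lies in the image of $\delta_\phi$ by Lemma \ref{lem:MV}. This image is $\{0,\alpha\}$, a contradiction.
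\end{proof}

We record one more property for use in Section \ref{sec:circles}.

\begin{lemma}
\label{lem:touch}
Let $U$ be a connected, relatively open subset of $F$. If the closures of two $\alpha$-domains $D$ and $D'$ both meet $U$, then $\ell^F_\alpha(D,D')$ vanishes on $F\sm U$.
\end{lemma}

\begin{proof}
The set $U$ lies in one component of the complement of the closed set $F\sm U$. This component is open, so it contains points $p\in D$ and $p'\in D'$. Then $\ell_\alpha^{F\sm U}(p,p')=0$, and we apply (L2).
\end{proof}

\section{Walls and trees}
\label{sec:walls}

Let $M$ be a Peano continuum without cut points. The construction in this section is standard in outline; compare \cite{Bow98,HM26}. We give a proof because our walls may be disconnected and may have infinitely many sides.

\Def A \emph{system of walls} is a nonempty null family $\sF$ of closed nowhere dense subsets of $M$, together with a partition of each $M\sm F$, $F\in\sF$, into at least two nonempty open sets called the \emph{sides} of $F$. We require, for distinct $F,F'\in\sF$, that:
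\begin{enumerate}
\item[(W1)] $F\cap F'$ does not separate $M$;
\item[(W2)] $F'$ meets at most one side of $F$.
\end{enumerate}

\begin{proposition}
\label{prop:tree}
A system of walls determines a simplicial tree $T$, on which the homeomorphisms preserving the system act without inversions. To each pair consisting of a wall and one of its sides there correspond, equivariantly, two edges of $T$; every edge arises in this way, and has the same stabilizer as the pair. Moreover:
\begin{enumerate}
\item If $M=\partial(G,\bbp)$ and $G$ preserves the system, then $G$ splits over the stabilizer of each edge.
\item Let $Y\subset M$ have at least two points and meet at most one side of each wall. Then no homeomorphism preserving the system and $Y$ acts hyperbolically on $T$.
\end{enumerate}
\end{proposition}

\begin{proof}
Every wall has at least two points, so $\sF$ is countable. By Baire's theorem the complement $M_0$ of the union of the walls is dense. A \emph{half-space} is a wall $F$ together with a set $P$ which is either a side of $F$ or the union of all but one of the sides. We denote it simply by $P$, and its \emph{opposite} is $P^*=M\sm(F\cup P)$. Write $P\leq Q$ if $P\cap M_0\subset Q\cap M_0$. This implies $\overline P\subset\overline Q$.

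We first check that $\leq$ is a partial order. Suppose that half-spaces $P$ and $P'$, with walls $F$ and $F'$, have the same intersection with $M_0$. Then so do their opposites, and hence $\overline P\cap\overline{P^*}\subset F\cap F'$. The set $\overline P\cap\overline{P^*}$ separates $M$. So $F=F'$ by (W1), and then $P=P'$.

Next we check that any two half-spaces $P$ and $P'$ are nested, meaning that they become disjoint after one or both are replaced by their opposites if necessary. This is clear if their walls $F$ and $F'$ coincide. Otherwise (W2) lets us arrange that $P\cap F'=\emptyset=P'\cap F$. Then the closure of $P\cap P'$ lies in $(P\cap P')\cup(F\cap F')$. So $P\cap P'$ is open and closed in the connected set $M\sm(F\cap F')$. It misses $P^*$, and is therefore empty.

Finally, for given $P\leq Q$ there are only finitely many $R$ with $P\leq R\leq Q$. Indeed $\diam R\geq\diam P$ and $\diam R^*\geq\diam Q^*$. By Lemma \ref{lem:small} the diameter of the wall of $R$ is bounded below, so there are finitely many possible walls. Fix $p\in P\cap M_0$ and $q\in Q^*\cap M_0$. For each wall, either $R$ is the side containing $p$, or $R^*$ is the side containing $q$.

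By Dunwoody's theorem \cite{Dun79}, the half-spaces are the oriented edges of a tree, with $\leq$ the natural order on oriented edges. Let $T$ be its barycentric subdivision, whose edges correspond to the half-spaces. An automorphism $g$ is hyperbolic if and only if $gP<P$ for some $P$, and then the edge $P$ lies on the axis of $g$.

(1) Given $P$, use (B1) to choose a loxodromic element $g$ with attracting point in $P$ and repelling point in $P^*$. For large $m$ the set $g^m\overline P$ lies in an arbitrarily small ball inside $P$, so $g^mP<P$. Thus the edge $P$ lies on an axis.

(2) Suppose that $g$ preserves $Y$ and that $gP<P$. Replacing $(g,P)$ by $(g^{-1},P^*)$ if necessary, we may assume that $Y\cap P^*=\emptyset$. Then $Y\cap g^jP^*=\emptyset$ for all $j$. A given wall occurs at most twice in the chain $P>gP>g^2P>\cdots$, so the diameters of these walls tend to zero. By Lemma \ref{lem:small}, the complement of the wall of $g^jP$ has a component $O_j$ with $\diam(M\sm O_j)\to0$. Since $\diam g^jP^*\geq\diam P^*$, we have $O_j\subset g^jP^*$ for large $j$. Hence $Y\subset M\sm O_j$ for large $j$, and $Y$ has diameter zero, a contradiction.
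\end{proof}

\section{Splitting theorem}
\label{sec:splitting}

In the next two results $M=\partial(G,\bbp)$ is $n$-admissible, with $n\geq2$, and is not a mod $2$ homology $n$-sphere.

\begin{lemma}
\label{lem:nowhere}
Every core is nowhere dense and has $\dim_k\leq n-1$.
\end{lemma}

\begin{proof}
Suppose that $\Core(\alpha)$ contains a nonempty open set $U$. Choose a loxodromic element $g$ with repelling point in $U$, and let $x$ be its attracting point. Every compact subset of $M\sm\{x\}$ lies in $g^jU$ for all large $j$. Thus the cores of the classes $g^j\alpha$, $j\geq0$, have diameters bounded below. By Lemma \ref{lem:null}, $g^m\alpha=\alpha$ for some $m\geq1$. Then $\Core(\alpha)$ contains every $g^{mj}U$, and so it equals $M$. This contradicts Proposition \ref{prop:dichotomy}(1). The dimension bound follows from Proposition \ref{prop:dichotomy}(2).
\end{proof}

\begin{proposition}
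\label{prop:core-splits}
If some core separates $M$, then $G$ splits over a subgroup of a relatively quasiconvex subgroup whose limit set has $\dim_k=n-1$.
\end{proposition}

\begin{proof}
For a closed set $F$, let $I(F)$ be the set of nonzero classes whose cores contain $F$. A separating set has at least two points. By (B2) and Lemma \ref{lem:null}, the numbers $|I(F)|$ are therefore uniformly bounded over separating sets $F$. Among the separating sets which are intersections of one or more cores, choose $F$ with $|I(F)|$ maximal. Then
\[
F=\bigcap_{\alpha\in I(F)}\Core(\alpha),
\]
and $F\cap\Core(\beta)$ does not separate $M$ for any nonzero $\beta\notin I(F)$. The same is true of every translate of $F$.

Let $\sF$ be the set of translates of $F$. Its members are nowhere dense by Lemma \ref{lem:nowhere}. A member $F'$ of diameter greater than $\epsilon$ is determined by $I(F')$, which is a subset of the finite set in Lemma \ref{lem:null}. So $\sF$ is null. Declare two points to be on the same side of $F'\in\sF$ if they lie in the same $\alpha$-domain of $F'$ for every $\alpha\in I(F')$. The sides are open. There are at least two of them, since $H^{n-1}(F')\neq0$ by Lemmas \ref{lem:nowhere} and \ref{lem:essential}.

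Let $F_1,F_2\in\sF$ be distinct. The sets $I(F_1)$ and $I(F_2)$ are distinct and have the same cardinality, so there is a class $\beta\in I(F_2)\sm I(F_1)$. The nowhere dense set $F_1\cap\Core(\beta)$ does not separate $M$, and hence neither does its subset $F_1\cap F_2$. By Proposition \ref{prop:noncrossing}, $\Core(\beta)$ meets at most one $\alpha$-domain of $F_1$ for each $\alpha\in I(F_1)$. So $F_2\subset\Core(\beta)$ meets at most one side of $F_1$. We have verified (W1) and (W2). By Proposition \ref{prop:tree}(1), $G$ splits over a subgroup of $\Stab_G(F)$.

Let $F_0$ be the perfect kernel of $F$. The set $F\sm F_0$ is countable and open in $F$, so it has dimension at most zero. As $n\geq2$, the restriction $H^{n-1}(F)\to H^{n-1}(F_0)$ is injective. Thus $F_0$ is a nonempty perfect set with $\dim_kF_0=n-1$, and its translates form a null family. By Proposition \ref{prop:null-qc}, $\Stab_G(F_0)$ is relatively quasiconvex with limit set $F_0$, and it contains $\Stab_G(F)$.
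\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:splitting}]
Assume that $M$ is not a mod $2$ homology $n$-sphere. By Proposition \ref{prop:core-splits} it suffices to find a core which separates $M$.

In case (a), Proposition \ref{prop:produce}(1) gives a core containing the separating sphere. This core is nowhere dense, so it separates.

In case (b), Proposition \ref{prop:produce}(2) gives a core $Y$ containing an $(n-1)$-cell. By Lemma \ref{lem:nowhere}, $\dim_kY=n-1$. By Lemma \ref{lem:null} and Proposition \ref{prop:null-qc}, $Y$ is homeomorphic to the boundary of a hyperbolic group. Hence $H^{n-1}(Y)\neq0$ by Theorem \ref{thm:known}(2), and $Y$ separates $M$ by (L3).
\end{proof}

Corollary \ref{cor:hyperbolic} follows from Theorem \ref{thm:splitting} and the next lemma.

\begin{lemma}
\label{lem:hyp-admissible}
Let $G$ be a non-elementary hyperbolic group such that $M=\partial G$ is $\clc^{n-1}$. Then $M$ is $n$-admissible, or $M$ is a mod $2$ homology $m$-sphere with $1\leq m\leq n-1$.
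\end{lemma}

\begin{proof}
Every point is conical, so both conditions of Lemma \ref{lem:puncture} hold at every point. In particular $M\sm\{x\}$ is connected. Since $M$ has no isolated points, $M$ is connected. If $M$ is not $n$-admissible, there is a least $m\leq n-1$ with $\rH^m(M)\neq0$, and $m\geq1$. Then $M$ is $m$-admissible. By Lemma \ref{lem:puncture}(2), a nonzero class in $H^m(M)$ vanishes on every proper compact subset of $M$. Its core is therefore $M$, and Proposition \ref{prop:dichotomy}(1) applies.
\end{proof}

\section{Separating circles in $\partial G$}
\label{sec:circles}

From now on $G$ satisfies the hypotheses of Theorem \ref{thm:surface}, and $M=\partial G$. By Lemma \ref{lem:hyp-admissible}, $M$ is $2$-admissible. It is not a mod $2$ homology $2$-sphere, so every core is nowhere dense and has $\dim_k\leq1$.

\subsection{Crossings}

A \emph{circle} is a simple closed curve, and a \emph{cut circle} is a circle which separates $M$. The \emph{sides} of a cut circle $C$ are the components of $M\sm C$. For each non-constant locally constant function $\phi$ on $M\sm C$, Proposition \ref{prop:produce}(1) gives a nonzero class $\alpha_\phi$ whose core contains $C$. If $C$ has exactly two sides, there is only one such class, and we call it \emph{the class of $C$}.

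Conversely, let $C$ be any circle in $\Core(\alpha)$. Since $H^1(C)=k$, it has exactly two $\alpha$-domains, so it is a cut circle. By Lemma \ref{lem:formula}, $\alpha=\alpha_\phi$, where $\phi$ is the indicator function of either $\alpha$-domain.

A cut circle $C'$ \emph{crosses} a cut circle $C$ if it meets two different sides of $C$. We call $C$ \emph{inseparable} if no cut circle crosses it.

\begin{lemma}
\label{lem:circles}
Let $C$ and $C'$ be cut circles.
\begin{enumerate}
\item No proper closed subset of $C$ separates $M$, and every side of $C$ has frontier $C$.
\item The circle $C$ has finitely many sides.
\item If $C'$ crosses $C$, then $C$ crosses $C'$, each has exactly two sides, and their classes are equal.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A proper closed subset of $C$ has $H^1=0$, so it does not separate, by Lemma \ref{lem:essential}. The frontier of a side is a closed subset of $C$ which does separate.

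(2) The map $\phi\mapsto\delta_\phi[C]$ is linear, and its kernel consists of the constant functions. Its image is finite by Lemma \ref{lem:null}.

(3) Suppose that $C$ does not cross $C'$. Then some side $O'$ of $C'$ misses $C$, and so lies in a side $O$ of $C$. By (1), $C'\subset\overline{O'}\subset O\cup C$, and $C'$ does not cross $C$. Thus crossing is symmetric.

Now choose a locally constant $\phi$ on $M\sm C$ which takes both values on $C'\sm C$. For every non-constant locally constant $\phi'$ on $M\sm C'$, the core of $\alpha_{\phi'}$ contains $C'$. So $\alpha_{\phi'}=\alpha_\phi$ by Lemma \ref{lem:MV}. By the proof of (2) there is only one such $\phi'$ up to adding a constant, which means that $C'$ has two sides. By symmetry so does $C$.
\end{proof}

\subsection{Blocks}

A \emph{block} is a pair $(\alpha,B)$, where $B$ is a component of $\Core(\alpha)$ with more than one point. We also refer to $B$ itself as a block, and to its $\alpha$-domains as the domains of the block. Every cut circle lies in a block.

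By Lemma \ref{lem:null} and Proposition \ref{prop:null-qc}, a core with at least two points is homeomorphic to the boundary of a hyperbolic group. Theorem \ref{thm:known}(3) then shows that every block is a Peano continuum without cut points. Combined with Lemma \ref{lem:null}, it also shows that for each $\epsilon>0$ there are only finitely many blocks $(\alpha,B)$ with $\diam B>\epsilon$.

A block contains a circle, and is nowhere dense. By (L2) it therefore has at least two domains. So the frontier of each domain is a closed subset of the block which separates $M$.

\begin{lemma}
\label{lem:domains-null}
The frontiers of the domains of all blocks form a null family.
\end{lemma}

\begin{proof}
It suffices to treat a single block $(\alpha,B)$. Let $U$ and $V$ be connected open subsets of $B$ with disjoint closures. Suppose that the frontiers of two domains $D$ and $D'$ each meet both $U$ and $V$. By Lemma \ref{lem:touch}, the class $\ell^B_\alpha(D,D')\in H^1(B)$ vanishes on $B\sm U$ and on $B\sm V$. Since $B$ is locally connected, Lemma \ref{lem:finite} shows that there are only finitely many such classes. For fixed $D$ the class determines $D'$. So only finitely many domains have a frontier meeting both $U$ and $V$. For each $\epsilon>0$, finitely many such products $U\times V$ cover the set of pairs in $B$ at distance at least $\epsilon$, and the lemma follows.
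\end{proof}

\begin{lemma}
\label{lem:one-side}
A block meets at most one side of each inseparable circle.
\end{lemma}

\begin{proof}
Any two points of a block lie on a circle in the block, and this is a cut circle.
\end{proof}

\begin{proposition}
\label{prop:inseparable}
The inseparable circles are exactly the frontiers of the domains of blocks.
\end{proposition}

\begin{proof}
Let $C$ be an inseparable circle, and let $(\alpha,B)$ be a block containing it. By Lemma \ref{lem:one-side}, one of the two $\alpha$-domains of $C$, say $P$, misses $B$. Let $O\subset P$ be a side of $C$, and let $D$ be the domain of $B$ containing $O$. By (L2), $D\subset P$. Hence
\[
C=\Fr O\subset\Fr D\subset\overline P\cap B=C.
\]

Conversely, let $D$ be a domain of a block $(\alpha,B)$. Since $\Fr D$ separates $M$, Lemma \ref{lem:essential} gives $H^1(\Fr D)\neq0$. In particular $\Fr D$ is not totally disconnected. By Lemma \ref{lem:domains-null} and Proposition \ref{prop:null-qc}, it is homeomorphic to the boundary of a hyperbolic group. By Theorem \ref{thm:known}(3), it contains a circle $C$. By (L2), $D$ lies in one $\alpha$-domain $P$ of $C$.

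We claim that $P\cap B=\emptyset$. If not, some component $W$ of $B\sm C$ lies in $P$. As $B$ has no cut points, the frontier of $W$ in $B$ has at least two points. As $B$ is locally arcwise connected, the points accessible by arcs from $W$ are dense in this frontier. So there is an arc $J$ with interior in $W$ and with distinct endpoints on $C$. These endpoints divide $C$ into two arcs $I_1$ and $I_2$. Let $\Theta=C\cup J$.

Choose $p\in D$, and choose a point $q$ in a side $O$ of $C$ which is not contained in $P$. Both $D$ and $O$ miss $\Theta$. Each lies in a single $\alpha$-domain of $\Theta$, the first by (L2) and the second because it is connected. Both have $C$ in their closures. Apply Lemma \ref{lem:touch}, taking for $U$ the interior of $I_1$ and then that of $I_2$. We find that $\ell^\Theta_\alpha(p,q)$ vanishes on the circles $I_2\cup J$ and $I_1\cup J$. These two circles generate the first homology of $\Theta$, so $\ell^\Theta_\alpha(p,q)=0$. By (L2), $\ell^C_\alpha(p,q)=0$. This contradicts $p\in P$ and $q\notin P$, and proves the claim.

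It follows that $\Fr D\subset\overline P\cap B=C$, so $\Fr D=C$. Finally, suppose that a cut circle $C'$ crosses $C$. By Lemma \ref{lem:circles}(3), $C$ has exactly two sides. These must be its two $\alpha$-domains, so the class of $C$ is $\alpha$. The class of $C'$ is then also $\alpha$, and $C'\subset\Core(\alpha)$. As $C'$ is connected and meets $C$, we have $C'\subset B$. But $C'$ meets both sides of $C$, one of which is $P$. This contradicts the claim, so $C$ is inseparable.
\end{proof}

The next proof adapts the counting argument behind Mac Lane's planarity criterion \cite{Mac37}.

\begin{lemma}
\label{lem:planar}
Every block embeds in $S^2$.
\end{lemma}

\begin{proof}
Let $(\alpha,B)$ be a block. By Claytor's theorem \cite{Cla34}, a Peano continuum without cut points embeds in $S^2$ unless it contains a copy of $K_5$ or $K_{3,3}$. Suppose that $\Gamma\subset B$ is such a graph, with $e$ edges, first Betti number $b$, and girth $\gamma$.

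By (L1) and (L3), $\Gamma$ has at least $b+1$ $\alpha$-domains. The frontier of each one separates $M$, so it has nonzero $H^1$ by Lemma \ref{lem:essential}. It therefore contains a cycle of $\Gamma$, and hence at least $\gamma$ edges. On the other hand, if $U$ is an open edge, the kernel of $H^1(\Gamma)\to H^1(\Gamma\sm U)$ has at most two elements. By Lemma \ref{lem:touch}, $U$ meets the frontiers of at most two $\alpha$-domains. Hence $\gamma(b+1)\leq2e$. For $K_5$ this reads $21\leq20$, and for $K_{3,3}$ it reads $20\leq18$.
\end{proof}

\section{Surface splitting theorem}
\label{sec:surface}

We keep the hypotheses of Section \ref{sec:circles}. The proofs reduce to the question of whether $M$ contains a block.

\begin{proposition}
\label{prop:canonical}
If $M$ contains a block, then there is a tree $T$ with all the properties listed in Theorem \ref{thm:decomposition}.
\end{proposition}

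\begin{proof}
Let $\sF$ be the set of inseparable circles, with their sides. By Proposition \ref{prop:inseparable} and Lemma \ref{lem:domains-null}, $\sF$ is a nonempty null family of nowhere dense sets. Two distinct circles meet in a proper closed subset of each, so (W1) holds by Lemma \ref{lem:circles}(1). Condition (W2) holds by the definition of inseparability. Thus $\sF$ is a system of walls, and it is preserved by every homeomorphism of $M$. Let $T$ be the tree of Proposition \ref{prop:tree}. The group $G$ splits over each edge stabilizer.

By (B2), the null family $\sF$ consists of finitely many $G$-orbits. Each $C\in\sF$ has finitely many sides, so $T/G$ is finite, and each edge stabilizer has finite index in some $\Stab_G(C)$. By Proposition \ref{prop:null-qc} and Theorem \ref{thm:known}(4), $\Stab_G(C)$ is a quasiconvex virtual surface group. This proves (1).

For (2), any cut circle lies in a block $B$. By Proposition \ref{prop:null-qc}, $\Stab_G(B)$ is quasiconvex with limit set $B$, and $B$ is planar by Lemma \ref{lem:planar}. By Lemma \ref{lem:one-side} and Proposition \ref{prop:tree}(2), no element of $\Stab_G(B)$ is hyperbolic on $T$. Being finitely generated, this subgroup fixes a vertex.
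\end{proof}

\begin{lemma}
\label{lem:codim}
If $G$ has a codimension one subgroup which is a virtual surface group, then $M$ contains a block.
\end{lemma}

\begin{proof}
Passing to a subgroup of finite index, we obtain a closed surface group $S$ of codimension one. There is then a set $A\subset G/S$, infinite and with infinite complement, such that $gA$ differs from $A$ by a finite set for each $g\in G$. The cocycle $g\mapsto gA+A$ represents a nonzero class in $H^1(G;k[G/S])$.

Let $P_*$ be a resolution of $k$ by finitely generated free $kG$-modules. Then
\[
\Hom_G(P_*,k[G/S])=\Hom_G(P_*,kG)\otimes_{kS}k.
\]
The modules $\Hom_G(P_q,kG)$ are free over $kS$, and $k$ has a free $kS$-resolution of length two. The resulting double complex gives a spectral sequence
\[
H_p\bigl(S;H^q(G;kG)\bigr)\Rightarrow H^{q-p}(G;k[G/S]),\qquad 0\leq p\leq2.
\]
By Theorem \ref{thm:known}(1) and admissibility, $H^q(G;kG)=0$ for $q\leq2$, and $H^3(G;kG)\cong H^2(M)$. The only possible nonzero term with $q-p=1$ is thus $H_2(S;H^2(M))$. By Poincar\'e duality for $S$, this is the subspace of $S$-invariant elements of $H^2(M)$. So $S$ fixes a nonzero class $\alpha\in H^2(M)$.

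We claim that $\Core(\alpha)$ contains the limit set of $S$. Let $x$ be a limit point. There are $s_i\in S$ and $y\in M$ such that $s_i^{-1}\to y$ locally uniformly on $M\sm\{x\}$. By the continuity of \v{C}ech cohomology, $\alpha$ vanishes on some closed neighborhood $N$ of $y$. By invariance it vanishes on each $s_iN$. Every compact subset of $M\sm\{x\}$ lies in some $s_iN$, so $x\in\Core(\alpha)$.

Since $S$ is one-ended, its limit set is connected. It has more than one point, so it lies in a block.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:surface} and \ref{thm:decomposition}]
We show that each of the conditions (1)--(5) of Theorem \ref{thm:surface} is equivalent to the existence of a block. Theorem \ref{thm:decomposition} then follows from Proposition \ref{prop:canonical}.

If there is a block, then (5) holds by Proposition \ref{prop:canonical}. Clearly (5) implies (4), and (4) implies (3). By Lemma \ref{lem:codim}, (3) implies that there is a block.

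A block contains a circle, which is a cut circle, so the existence of a block implies (2). Assume (2), let $C$ be a cut circle, and let $x\in C$. Choose an arc $I\subset C$ which is a neighborhood of $x$ in $C$, and a connected open neighborhood $U$ of $x$ with $U\cap C\subset I$. By Lemma \ref{lem:circles}(1), the set $U\sm I=U\sm C$ meets every side of $C$, so it is disconnected. This gives (1). Finally, if (1) holds, then some core contains an arc by Proposition \ref{prop:produce}(2), and so there is a block.
\end{proof}

\end{document}
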